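\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\G{{\mathbf G}}
\def\OO{{\mathcal O}}
\def\fa{{\mathfrak a}}
\def\fg{{\mathfrak g}}
\def\fh{{\mathfrak h}}
\def\fl{{\mathfrak l}}
\def\fm{{\mathfrak m}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fq{{\mathfrak q}}
\def\fs{{\mathfrak s}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Degenerate Eisenstein series]{Quantum unique ergodicity for degenerate Eisenstein series -- The case of an abelian unipotent radical}
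\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove quantum unique ergodicity for the Eisenstein series of a Chevalley group of rank at least two which are induced from a character of a maximal parabolic subgroup with abelian unipotent radical.
Among them are Siegel's real analytic Eisenstein series of every genus $n\geq 2$ and Koecher's zeta functions.
Differential equations make the limit measures invariant under the Levi subgroup.
These measures, which a priori are infinite, are then determined by unipotent dynamics and Hecke operators.
No bounds for $L$-functions are used.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
The quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RS} predicts that the mass of automorphic forms of large eigenvalue becomes equidistributed.
Eisenstein series are not square integrable, so for them one compares the masses of two compact sets.
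Luo and Sarnak~\cite{LS} prove that for the modular group the quotient of these masses tends to the quotient of the volumes, and Jakobson~\cite{Ja} lifts this to phase space.
Koyama~\cite{Ko} and Truelsen~\cite{Tr} treat Bianchi and Hilbert modular groups.
For simple groups of higher rank the closest result we know is that of Zhang~\cite{Zh}. It concerns the series for the parabolic subgroup of type $(n-1,1)$ of $\GL_n$, that is Epstein's zeta function.

All these proofs express the integrals of $\lvert E\rvert^2$ against automorphic forms by $L$-functions and apply subconvex bounds.
For Siegel's Eisenstein series no such expression is known, already in genus two.
The same obstacle occurs for their cuspidal relatives, the Saito--Kurokawa lifts, whose mass is shown to equidistribute by J\"a\"asaari, Lester and Saha~\cite{JLS} under the generalized Riemann hypothesis.
We settle the problem for Siegel's series unconditionally and in every genus.
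Let $\Sp_n$ be the symplectic group of genus $n$, let $\Gamma_P\subset\Sp_n(\ZZ)$ be the subgroup of block upper triangular matrices, and let
\begin{equation*}
 E^{(n)}(Z,s)\:=\:\sum_{\gamma\in\Gamma_P\backslash\Sp_n(\ZZ)}\det(\im\gamma Z)^s
\end{equation*}
on the Siegel halfspace $\mathcal H_n$. The critical line is $\re s=\frac{n+1}{4}$.

\begin{thm}\label{thm_siegel}
Let $n\geq 2$, and let $B_1,B_2\subset\Sp_n(\ZZ)\backslash\mathcal H_n$ be compact Jordan measurable sets of positive volume. Then
\begin{equation*}
 \lim_{\lvert t\rvert\to\infty}\:
 \frac{\int_{B_1}\lvert E^{(n)}(Z,\frac{n+1}{4}+it)\rvert^2\,d\!\vol}{\int_{B_2}\lvert E^{(n)}(Z,\frac{n+1}{4}+it)\rvert^2\,d\!\vol}
 \:=\:\frac{\vol(B_1)}{\vol(B_2)}\:.
\end{equation*}
\end{thm}

The proof depends on the Siegel parabolic only through the commutativity of its unipotent radical.
So let $\G$ be a simply connected, almost simple Chevalley group of rank at least two. Let $G=\G(\RR)$ and $\Gamma=\G(\ZZ)$, and let $X=G/K$ be the symmetric space.
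Let $P=MN$ be a standard maximal parabolic subgroup with $N$ abelian, and let $E_t$, $t\in\RR$, be its spherical degenerate Eisenstein series on the critical line (Definition~\ref{def_E}).
The general result is the following. It holds in phase space as well (Theorem~\ref{thm_main}).

\begin{thm}\label{thm_general}
For compact Jordan measurable sets $B_1,B_2\subset\Gamma\backslash X$ of positive volume,
\begin{equation*}
 \lim_{\lvert t\rvert\to\infty}\:\frac{\int_{B_1}\lvert E_t\rvert^2\,dx}{\int_{B_2}\lvert E_t\rvert^2\,dx}\:=\:\frac{\vol(B_1)}{\vol(B_2)}\:.
\end{equation*}
\end{thm}

For $\SL_n$, $n\geq3$, this covers all maximal parabolic subgroups, that is Koecher's sums over the sublattices of any given rank.
For split spin groups it covers the stabilizers of an isotropic line and, in even dimension, of a maximal isotropic subspace.
It also covers the parabolic subgroups of $E_6$ and $E_7$ with Levi factors of type $D_5$ and $E_6$.

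We follow the plan of Lindenstrauss~\cite{Li} and of Silberman and Venkatesh~\cite{SV1,SV2}, which is to classify the limit measures.
Silberman~\cite{Si} constructs the lift to phase space for degenerate spectral parameters, and Nelson and Venkatesh~\cite{NV} apply Ratner's theorems to limit measures of automorphic forms.
Hecke operators are used against closed orbits in \cite{RS,BL,SV2}, and by de Faveri and Shem-Tov~\cite{FS} for non-tempered lifts to hyperbolic $4$-space.
For Eisenstein series the additional difficulty is the infinite total mass.
It is not clear at first that a normalization with non-zero, locally finite limits exists. Further, these limits may charge orbits which run into the cusps.

The normalization is obtained from the Hecke relations (Proposition~\ref{prop_apriori}).
Quantizing the equations of a semisimple adjoint orbit, we find a system of differential equations for $E_t$. This gives (Proposition~\ref{prop_invariance}):

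\begin{thm}
Every limit measure lifts to a Radon measure on $\Gamma\backslash G$ which is invariant under the whole Levi subgroup $M$.
\end{thm}

Such a measure is a multiple of the Haar measure, apart from its share on countably many rational $M$-orbits (section~\ref{sec_invariant}).
These orbits are excluded by comparing the norm of a Poincar\'e series with a Hecke eigenvalue of $E_t$ whose leading term has absolute value independent of $t$ (section~\ref{sec_poincare}).

The method has limits. It yields no rate of convergence. In contrast to \cite{LS} and \cite{Zh}, it does not determine the growth of $\int_{B_1}\lvert E_t\rvert^2$ itself, which one expects to be a multiple of $\log\lvert t\rvert$.
If $N$ is not abelian, there are reductive groups strictly between $M$ and $G$, and our estimate does not exclude all their orbits.

\section{Hecke operators}\label{sec_hecke}
Let $r\geq 2$ be the rank of $\G$. Fix a split torus $\mathbf T$ and a Borel subgroup $\mathbf T\mathbf N_0$ over $\ZZ$.
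We write $\alpha_1,\dots,\alpha_r$ for the simple roots, $\varpi_1,\dots,\varpi_r$ for the fundamental weights, $W$ for the Weyl group and $X_\ast$ for the lattice of cocharacters.
The group $G$ is connected. Let $K$ be the fixed group of the Chevalley involution, and let $\fg=\mathfrak k\oplus\fs$ be the Cartan decomposition.
Let $a(g)\in A_0=\exp\fa_0$ be the middle component of $g\in G=N_0A_0K$.
A subspace of $\fg$ is called rational if it is spanned by elements of $\fg(\ZZ)$.

As $N$ is abelian, there is $\xi_0\in\fa_0$ such that
\begin{equation*}
 \fg\:=\:\fn^-\oplus\fm\oplus\fn^+
\end{equation*}
is the decomposition into the eigenspaces of $\ad\xi_0$ for the eigenvalues $-1,0,1$. Here $\fn^+$ is the Lie algebra of $N$, and $M$ is the centralizer of $\xi_0$.
Put $\fp^\pm=\fm\oplus\fn^\pm$, $\fl=[\fm,\fm]$, $\fa=\RR\xi_0$ and $A=\exp\fa$, so that $\fm=\fl\oplus\fa$.
Since $r\geq2$, the algebra $\fl$ is non-zero and split semisimple, and $\fn^\pm$ are non-trivial irreducible $\fl$-modules, which together generate $\fg$.
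In particular, the centralizer of $\fl$ in $\fg$ is $\fa$.

Write the half sum of the positive roots as $\rho=\rho_M+\rho_P$, according to the roots in $\fm$ and in $\fn^+$.
We identify $\fg$ with its dual by one quarter of the Killing form. Then $\rho_P$ corresponds to $\xi_0$. The same form gives the norm $\lvert\cdot\rvert$ on $\fa_0$ and its dual, and the metric on $X$.
For $\kappa\in X_\ast$ put
\begin{equation*}
 \lVert\kappa\rVert_G\:=\:\frac12\sum_{\alpha>0}\lvert\langle\alpha,\kappa\rangle\rvert\:,\qquad
 \lVert\kappa\rVert_M\:=\:\frac12\sum_{\alpha>0\text{ in }\fm}\lvert\langle\alpha,\kappa\rangle\rvert\:.
\end{equation*}

Let $p$ be a prime and $K_p=\G(\ZZ_p)$. For dominant $\mu\in X_\ast$ let $\Delta_\mu$ be the intersection of $\G(\ZZ[\frac1p])$ with $K_p\mu(p)K_p$.
Then $\Gamma\backslash\Delta_\mu$ is in bijection with $K_p\backslash K_p\mu(p)K_p$, and the Hecke operator on functions on $\Gamma\backslash G$ is
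\begin{equation*}
 T_\mu\phi(g)\:=\:\sum_{\delta\in\Gamma\backslash\Delta_\mu}\phi(\delta g)\:.
\end{equation*}
Let $n_\mu(\kappa)$ be the number of cosets $K_p\delta\subset K_p\mu(p)K_p$ meeting $\kappa(p)\mathbf N_0(\QQ_p)$. Then $S_\mu(\kappa)=p^{\langle\rho,\kappa\rangle}n_\mu(\kappa)$ is the Satake transform of the double coset.
We use the following facts (\cite{Ma}, \cite{Gr}). The Satake transform takes convolution on $\G(\QQ_p)$ to convolution on $X_\ast$.
The function $S_\mu\geq0$ is supported in the convex hull of $W\mu$, hence in the ball $\lvert\kappa\rvert\leq\lvert\mu\rvert$, and
\begin{equation}\label{eq_satake}
 S_\mu(\kappa)=p^{\lVert\mu\rVert_G}\ \text{ for }\kappa\in W\mu\:,\qquad S_\mu(\kappa)\ll p^{\lVert\mu\rVert_G}\ \text{ for all }\kappa\:.
\end{equation}
Further, the double coset $\mathbf M(\ZZ_p)\kappa(p)\mathbf M(\ZZ_p)$ consists of $O(p^{2\lVert\kappa\rVert_M})$ cosets of $\mathbf M(\ZZ_p)$.
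Implied constants never depend on $p$.

\begin{defn}\label{def_mu}
Fix a non-zero $\kappa_0\in X_\ast$ which is a positive multiple of $-\rho_M$. From now on $\mu$ denotes the dominant element of $W\kappa_0$, and
\begin{equation*}
 \eta\::=\:\langle-\rho_M,\kappa_0\rangle\:=\:\lvert\rho_M\rvert\,\lvert\mu\rvert\:\in\:\tfrac12\ZZ_{>0}\:.
\end{equation*}
For $h\in\G(\QQ_p)$ let $c(h)$ be the number of cosets $K_p\delta\subset K_p\mu(p)K_p$ for which $\delta h\in K_p\mu(p)K_p$.
\end{defn}

\begin{lem}\label{lem_returns}
The function $c$ is $K_p$-biinvariant and satisfies
\begin{equation*}
 \sum_{h\in\mathbf M(\QQ_p)/\mathbf M(\ZZ_p)}c(h)\:\ll\:p^{2\lVert\mu\rVert_G+2\eta-\frac12}\:.
\end{equation*}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{lem_returns}]
Let $\mu^\ast$ be the dominant conjugate of $-\mu$. The function $c$ is the convolution of the characteristic functions of the double cosets of $\mu^\ast$ and $\mu$. So it is biinvariant, and
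\begin{equation*}
 \sum_{\kappa\text{ dominant}}c(\kappa(p))\,S_\kappa\:=\:S_{\mu^\ast}\ast S_\mu\:.
\end{equation*}
All terms are non-negative. Evaluating at $\kappa$ and using (\ref{eq_satake}), we find that $c(\kappa(p))=0$ unless $\lvert\kappa\rvert\leq2\lvert\mu\rvert$, and that $c(\kappa(p))\ll p^{2\lVert\mu\rVert_G-\lVert\kappa\rVert_G}$.
By the Cartan decomposition of $\mathbf M(\QQ_p)$, the sum in question is
\begin{equation*}
 \ll\:p^{2\lVert\mu\rVert_G}\sum_{\lvert\kappa\rvert\leq2\lvert\mu\rvert}p^{2\lVert\kappa\rVert_M-\lVert\kappa\rVert_G}\:.
\end{equation*}
For $\kappa=0$ the last exponent is $0\leq2\eta-\frac12$. Let $\kappa\neq0$.
The number $\lVert\kappa\rVert_M$ is the value of $\rho_M$ on a Weyl conjugate of $\kappa$, so it is at most $\lvert\rho_M\rvert\,\lvert\kappa\rvert\leq2\eta$.
As $\fn^\pm$ generate $\fg$, some root in $\fn^+$ does not vanish on $\kappa$. Hence $\lVert\kappa\rVert_M-\lVert\kappa\rVert_G\leq-\frac12$. Adding the two inequalities gives the claim.
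\end{proof}

\section{Eisenstein series}\label{sec_eisenstein}
\begin{defn}\label{def_E}
For $\re s>1$ let
\begin{equation*}
 E(g,s)\::=\:\sum_{\gamma\in(\Gamma\cap P)\backslash\Gamma}f_s(\gamma g)\:,\qquad f_s(g)\::=\:a(g)^{(1+s)\rho_P}\:.
\end{equation*}
This series has a meromorphic continuation to $\CC$, which is holomorphic on $\re s=0$ (\cite{La}, \cite{MW}). We put $E_t:=E(\cdot,it)$.
\end{defn}
As $E_{-t}=\overline{E_t}$, we assume $t>0$. The spectral parameter of $E_t$ is $\Lambda=it\rho_P-\rho_M$.
So $E_t$ is an eigenfunction of the Laplacian with eigenvalue $-(1+t^2)\lvert\rho_P\rvert^2$, and for every dominant $\mu'$ it is an eigenfunction of $T_{\mu'}$ with eigenvalue
\begin{equation}\label{eq_eigenvalue}
 \lambda_{\mu'}(t)\:=\:\sum_{\kappa\in X_\ast}S_{\mu'}(\kappa)\,p^{\langle\Lambda,\kappa\rangle}\:.
\end{equation}
For fixed $p$ and $\mu'$ this is a bounded function of $t$.
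The constant term of $E_t$ along $N_0$ is a linear combination of the characters $a^{\rho+w\Lambda}$, $w\in W$, in which $w=1$ has coefficient one. These characters are distinct, so $E_t\neq0$. Being real analytic, $E_t$ vanishes on no open set.

\begin{lem}\label{lem_eigenvalue}
Uniformly in $t$, we have $\lvert\lambda_\mu(t)\rvert=p^{\lVert\mu\rVert_G+\eta}\bigl(1+O(p^{-1/2})\bigr)$.
\end{lem}
\begin{proof}[Proof of Lemma~\ref{lem_eigenvalue}]
On the ball $\lvert\kappa\rvert\leq\lvert\mu\rvert$ the linear form $\re\Lambda=-\rho_M$ attains its maximum $\eta$ only at $\kappa_0$. Its values on $X_\ast$ are half-integral. Now apply (\ref{eq_satake}) to (\ref{eq_eigenvalue}).
\end{proof}

The next estimate makes up for the missing $L^2$-norm.

\begin{prop}\label{prop_apriori}
There is a compact set $\Omega_0\subset\Gamma\backslash G$ with non-empty interior such that for every compact $\Omega\subset\Gamma\backslash G$ and all $t$,
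\begin{equation*}
 \lVert E_t\rVert_{L^2(\Omega)}\:\leq\:C(\Omega)\,\lVert E_t\rVert_{L^2(\Omega_0)}\:.
\end{equation*}
\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_apriori}]
{\it Heights.}
Let $V_i$ be the representation of highest weight $\varpi_i$, with a $K$-invariant norm and a Chevalley lattice $V_i(\ZZ)$. This lattice is the sum of its weight spaces. Let $e_i$ generate the highest one. Put
\begin{equation*}
 d_i(g)\:=\:\min_{0\neq v\in V_i(\ZZ)}\lVert g^{-1}v\rVert\:,\qquad d\:=\:d_1\cdots d_r\:.
\end{equation*}
These are continuous functions on $\Gamma\backslash X$.
By reduction theory~\cite{Bo}, there are $0<c_0<1$ and a compact set $\Xi\subset G$ such that every point of $\Gamma\backslash G$ has a representative $g=az$ with $z\in\Xi$, $a\in A_0$ and $a^{\alpha_i}\geq c_0$ for all $i$. We call such a product reduced.
Every weight of $V_i$ other than $\varpi_i$ arises from $\varpi_i-\alpha_i$ by subtracting simple roots. So for reduced $g=az$,
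\begin{equation}\label{eq_reduced}
 d_i(g)\asymp a^{-\varpi_i}\:,\qquad \lVert g^{-1}v\rVert\gg a^{\alpha_i-\varpi_i}\quad\text{for }v\in V_i(\ZZ)\setminus\ZZ e_i\:.
\end{equation}
In particular $d(g)\asymp a^{-\rho}$. Hence the sets $\{d\geq\varepsilon\}\subset\Gamma\backslash G$ are compact, and if $d(g)$ is small, then some $a^{\alpha_j}$ is large.

{\it A Hecke relation leading out of the cusp.}
Fix positive multiples $\mu_j\in X_\ast$ of the fundamental coweights, and put $m_{ij}=\langle\varpi_i,\mu_j\rangle$.
Let $g=az$ be reduced with $a^{\alpha_j}\geq p^{\langle\alpha_j,\mu_j\rangle+1}$.
Then $y=\mu_j(p)^{-1}g=a'z$ is reduced too, with $a'^{\alpha_j}\geq p$ and $a'^{-\varpi_i}=p^{m_{ij}}a^{-\varpi_i}$. We claim that
\begin{equation}\label{eq_lower}
 d(y)\gg p\,d(g)\:,\qquad d(\delta y)\gg p\,d(g)\quad\text{for }\delta\in\Delta_{\mu_j}\setminus\Gamma\mu_j(p)\:.
\end{equation}
The first bound follows from (\ref{eq_reduced}).
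For any $\delta\in\Delta_{\mu_j}$ we have $\delta^{-1}V_i(\ZZ)\subset p^{-m_{ij}}V_i(\ZZ)$, and so $d_i(\delta y)\gg a^{-\varpi_i}$ for all $i$. It remains to gain a factor $p$ for $i=j$.

Let $w=p^{-m_{jj}}v$ be a non-zero element of $\delta^{-1}V_j(\ZZ)$.
If $v\notin\ZZ e_j$ or $v\in p\ZZ e_j$, then $\lVert y^{-1}w\rVert\gg p\,a^{-\varpi_j}$ by (\ref{eq_reduced}).
Otherwise $\delta e_j\in p^{m_{jj}}V_j(\ZZ_p)$. For $\delta\in K_p\kappa(p)\mathbf N_0(\QQ_p)$ this means $\langle\varpi_j,\kappa\rangle\geq\langle\varpi_j,\mu_j\rangle$.
As $\lvert\kappa\rvert\leq\lvert\mu_j\rvert$ and $\mu_j$ is a positive multiple of $\varpi_j$, we get $\kappa=\mu_j$.
But $n_{\mu_j}(\mu_j)=1$ by (\ref{eq_satake}), so $\delta\in\Gamma\mu_j(p)$. This proves (\ref{eq_lower}).

{\it Induction.}
Fix $p$ so large that the left hand sides in (\ref{eq_lower}) are at least $2d(g)$.
Choose $\varepsilon_0$ such that every reduced $g$ with $d(g)\leq\varepsilon_0$ satisfies the above hypothesis for some $j$.
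The eigenvalue equation gives, for all $g'\in G$,
\begin{equation*}
 E_t(g')\:=\:\lambda_{\mu_j}(t)E_t(\mu_j(p)^{-1}g')\:-\sum_{\substack{\delta\in\Gamma\backslash\Delta_{\mu_j}\\ \delta\notin\Gamma\mu_j(p)}}E_t(\delta\mu_j(p)^{-1}g')\:.
\end{equation*}
For $g'$ in a small neighborhood of $g$, all arguments on the right satisfy $d\geq\frac32d(g)$. Left translations preserve the Haar measure, and $\lambda_{\mu_j}(t)$ is bounded.
For $\varepsilon\leq\varepsilon_0$ we cover $\{\frac23\varepsilon\leq d\leq\varepsilon\}$ by finitely many such neighborhoods. It follows that the norm of $E_t$ on $\{d\geq\frac23\varepsilon\}$ is at most $C(\varepsilon)$ times its norm on $\{d\geq\varepsilon\}$.
So $\Omega_0=\{d\geq\varepsilon_0\}$ has the required property.
\end{proof}

\section{Action of the enveloping algebra on Eisenstein series}\label{sec_action}
Let $\OO=\Ad(G)\xi_0\cong G/M$. The complex orbit $\OO_\CC\cong G_\CC/M_\CC$ is a smooth closed subvariety of $\fg_\CC$, and $M_\CC$ is connected.
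We regard elements $q$ of the symmetric algebra $S(\fg_\CC)$ as polynomials on $\fg^\ast=\fg$. By symmetrization they act on functions $\phi$ on $X$ and $F$ on $G$,
\begin{equation*}
 q(D)\phi(x)=q(\partial_Y)\phi(\exp(Y)x)\big|_{Y=0}\:,\qquad q(R)F(g)=q(\partial_Y)F(g\exp Y)\big|_{Y=0}\:.
\end{equation*}
If $q=\sum q_d$ with $q_d$ homogeneous of degree $d$, we put
\begin{equation*}
 q^{[s]}\:=\:\sum_d s^{-d}q_d\:,\qquad q^\dagger\:=\:\sum_d(-1)^d\,\overline{q_d}\:.
\end{equation*}
The formal adjoint of $q(D)$ is $q^\dagger(D)$, and $(q^{[-\bar s]})^\dagger=\bar q^{[s]}$.
Let $I(s)$ be the space of smooth functions on $G$ with $F(bg)=f_s(b)F(g)$ for $b\in P$.
That the annihilator of $I(s)$ deforms the ideal of $\OO_\CC$ is a known principle (see for example \cite{OO}). We prove the version we need.

\begin{prop}\label{prop_equations}
Let $q$ be a real polynomial vanishing on $\OO_\CC$. There are finitely many polynomials $q_{(l)}$ and rational functions $c_l(s)$ vanishing at infinity such that
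\begin{equation}\label{eq_Rs}
 \mathcal R_s\::=\:q^{[s]}+\sum_l c_l(s)\,q_{(l)}^{[s]}
\end{equation}
has the following property. For all large $t$ the operator $\mathcal R_{it}(D)$ is formally selfadjoint and annihilates $E_t$.
\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_equations}]
{\it A criterion for annihilating $I(s)$.}
Let $V$ be a finite dimensional representation of $G$, and let $Q\in(V\otimes S(\fg_\CC))^G$, that is an equivariant polynomial map $\fg_\CC\to V$.
Let $\chi$ be the character $(1+s)\rho_P$ of $\fp^+$, and let
\begin{equation*}
 \mathcal M\:=\:\CC_\chi\otimes_{\mathfrak U(\fp^+_\CC)}\mathfrak U(\fg_\CC)\:=\:\bigoplus_{j\geq0}S^j(\fn^-_\CC)\:.
\end{equation*}
For $u\in\mathfrak U(\fg_\CC)$ the functional $F\mapsto(uF)(1)$ on $I(s)$ depends only on the image of $u$ in this right module.
Let $\Phi=\sum_j\Phi_j\in V\otimes\mathcal M$ be the image of the symmetrization of $Q^{[s]}$.
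If $\Phi=0$, then $Q^{[s]}(R)F(1)=0$ for all $F\in I(s)$, and by equivariance $Q^{[s]}(R)$ annihilates $I(s)$.

The invariance of $Q$ under $Y\in\fp^+$ reads $Y\Phi+\chi(Y)\Phi=\Phi Y$, where $Y$ acts on $V$ from the left and on $\mathcal M$ from the right.
For $Y\in\fm$ this shows $\Phi_0\in V^\fm$. For $Y\in\fn^+$ it shows
\begin{equation}\label{eq_recursion}
 \Phi_jY\:=\:Y\Phi_{j-1}\qquad(j\geq1)\:.
\end{equation}
Such a $Y$ maps $S^j(\fn^-_\CC)$ to $S^{j-1}(\fn^-_\CC)$ by $s\,\iota_Y$ plus an operator independent of $s$. Here $\iota_Y$ is the derivation with $\iota_YY'=\rho_P([Y',Y])$ for $Y'\in\fn^-$.
This pairing of $\fn^-$ and $\fn^+$ is a non-zero multiple of the Killing form, so it is perfect.
Hence for large $\lvert s\rvert$ no non-zero element of degree $1\leq j\leq\deg Q$ is killed by $\fn^+$. By (\ref{eq_recursion}), $\Phi_0=0$ then implies $\Phi=0$.
Finally, by the Poincar\'e--Birkhoff--Witt theorem, $\Phi_0=\Phi_0(Q,s)$ is a polynomial in $s^{-1}$ with constant term $Q(\xi_0)$.

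{\it Correction of the lower terms.}
The translates of $q$ span a finite dimensional space. So $q$ is a component of some $Q$ as above with $Q(\xi_0)=0$.
Every vector of $V^\fm$ defines an equivariant regular map $\OO_\CC\to V$. It extends equivariantly to $\fg_\CC$, because $\OO_\CC$ is closed and $G_\CC$ is reductive.
So there are equivariant $Q_{(l)}$ whose values at $\xi_0$ form a basis of $V^\fm$. The linear system
\begin{equation*}
 \Phi_0(Q,s)+\sum_lc_l(s)\,\Phi_0(Q_{(l)},s)\:=\:0
\end{equation*}
is solved by rational functions $c_l(s)=O(\lvert s\rvert^{-1})$.
Taking the component in question, we get an element $\mathcal P_s$ of the shape (\ref{eq_Rs}) such that $\mathcal P_s(R)$ annihilates $I(s)$ for all large $\lvert s\rvert$.
Integration over $K$ is a non-degenerate invariant sesquilinear pairing of $I(s)$ with $I(-\bar s)$. So $(\mathcal P_{-\bar s})^\dagger(R)$ annihilates $I(s)$ as well. As $q$ is real,
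\begin{equation*}
 \mathcal R_s\:=\:\tfrac12\bigl(\mathcal P_s+(\mathcal P_{-\bar s})^\dagger\bigr)
\end{equation*}
again has the shape (\ref{eq_Rs}), and $\mathcal R_{it}^\dagger=\mathcal R_{it}$.

{\it Passage to the Eisenstein series.}
For $g\in G$ the function $F_g=f_s(\,\cdot\,g)$ belongs to $I(s)$. The operator $\mathcal R_s(D)$ takes $f_s(\gamma g)$, as a function of $g$, to $(\mathcal R_s(R)F_g)(\gamma)=0$.
So $\mathcal R_s(D)E(\cdot,s)=0$ for large $\re s$, and the claim follows by meromorphic continuation.
\end{proof}

\section{Limit measures}\label{sec_limit}
Let $t_j\to\infty$. Put $\hbar=t_j^{-1}$ and $u_j=E_{t_j}/\lVert E_{t_j}\rVert_{L^2(\Omega_0)}$.
By Proposition~\ref{prop_apriori}, the sequence $u_j$ is bounded in $L^2_{\mathrm{loc}}(X)$.
So a subsequence has a semiclassical measure $\sigma$ (see \cite[Chapters 5 and 14]{Zw}). This is a positive Radon measure on $T^\ast X$ with
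\begin{equation*}
 \langle\mathrm{Op}_\hbar(\psi)u_j,u_j\rangle\to\int\psi\,d\sigma\:,\qquad \lVert\mathrm{Op}_\hbar(\psi)u_j\rVert^2\to\int\lvert\psi\rvert^2\,d\sigma
\end{equation*}
for $\psi\in C_c^\infty(T^\ast X)$. Here $\mathrm{Op}_\hbar$ is any quantization with compactly supported kernels.
The construction commutes with isometries, so $\sigma$ is $\Gamma$-invariant.
By the Laplace equation, $\hbar\nabla u_j$ is bounded in $L^2_{\mathrm{loc}}(X)$ too. So no mass is lost in the fibres, and the projection of $\sigma$ to $X$ is the vague limit of $\lvert u_j\rvert^2dx$. As $\Omega_0$ is compact, $\sigma\neq0$.

We identify $T^\ast X$ with $G\times_K\fs$. The moment map is $J([g,\xi])=\Ad(g)\xi$.
Since $\OO_\CC\cap\fs=\Ad(K)\xi_0$, the map $g\mapsto[g,\xi_0]$ identifies $G/K_M$ with $J^{-1}(\OO_\CC)$, where $K_M=K\cap M$.

\begin{prop}\label{prop_invariance}
The measure $\sigma$ is supported on $G/K_M$. Its right $K_M$-invariant lift $\nu$ to $G$ is left invariant under $\Gamma$ and right invariant under $M$.
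\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_invariance}]
Let $q$ be a real polynomial vanishing on $\OO_\CC$. The operator $\mathcal R=\mathcal R_{it_j}(D)$ of Proposition~\ref{prop_equations} is a semiclassical differential operator with principal symbol $q\circ J$.
From $\mathcal Ru_j=0$ we get $(q\circ J)\sigma=0$, which is the statement on the support.
As $\mathcal R$ is formally selfadjoint, also $\hbar^{-1}\langle[\mathcal R,\mathrm{Op}_\hbar(\psi)]u_j,u_j\rangle=0$. Therefore
\begin{equation}\label{eq_poisson}
 \int\{q\circ J,\psi\}\,d\sigma\:=\:0\:.
\end{equation}
Up to sign, the Hamiltonian field of $q\circ J$ at a point $z$ is the infinitesimal left translation by the gradient $\nabla q(J(z))\in\fg$.
For $\xi\in\OO$ and varying $q$, the gradients $\nabla q(\xi)$ span the orthogonal complement of the tangent space $[\fg,\xi]$. This complement is the centralizer of $\xi$.

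A local section of $G\to\OO$ gives coordinates $(\xi,m)\in\OO'\times M$ on $G$, with $\OO'\subset\OO$ open. In these coordinates the field lifts to
\begin{equation*}
 (\xi,m)\:\longmapsto\:\bigl(0,\,Y_q(\xi)\,m\bigr)\:,
\end{equation*}
where the $Y_q(\xi)$ span $\fm$ for each $\xi$. The lift commutes with the right action of $K_M$.
So by (\ref{eq_poisson}), the derivative of any function in $C_c^\infty(\OO'\times M)$ along this field has $\nu$-integral zero.
This property persists if we multiply the field by a smooth function of $\xi$. Hence it holds for all fields $(0,Ym)$ with constant $Y\in\fm$.
Thus $\nu$ is invariant under left translation of $m$ by the identity component $M^0$. As $M^0$ is unimodular, $\nu$ is right $M^0$-invariant. Finally, $M=M^0K_M$.
\end{proof}

Accordingly, $\nu$ arises by integrating a fixed Haar measure $\ell$ on the cosets $gM$ against a $\Gamma$-invariant Radon measure $\omega$ on $\OO$.
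We denote the induced measure on $\Gamma\backslash G$ by $\nu$ as well, and we put
\begin{equation*}
 \beta(g)\::=\:\omega\bigl(\{\Ad(g)\xi_0\}\bigr)^{1/2}\:.
\end{equation*}

\begin{lem}\label{lem_recurrence}
For all large $p$ and all $g\in G$,
\begin{equation*}
 \sum_{\delta\in\Gamma\backslash\Delta_\mu}\beta(\delta g)\:\geq\:\tfrac12\,p^{\lVert\mu\rVert_G+\eta}\,\beta(g)\:.
\end{equation*}
\end{lem}
\begin{proof}[Proof of Lemma~\ref{lem_recurrence}]
Apply $\mathrm{Op}_\hbar(\psi)$ to $\lambda_\mu(t_j)u_j=\sum_\delta u_j\circ\delta$. The triangle inequality and Lemma~\ref{lem_eigenvalue} give
\begin{equation*}
 \tfrac12\,p^{\lVert\mu\rVert_G+\eta}\Bigl(\int\lvert\psi\rvert^2d\sigma\Bigr)^{1/2}\:\leq\:\sum_{\delta\in\Gamma\backslash\Delta_\mu}\Bigl(\int\lvert\psi\circ\delta^{-1}\rvert^2d\sigma\Bigr)^{1/2}\:.
\end{equation*}
Let $C\subset gM$ be compact and right $K_M$-invariant with $\ell(C)>0$, and let $\psi$ decrease to the characteristic function of $C/K_M$. The claim follows from $\nu(\delta C)=\beta(\delta g)^2\ell(C)$.
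\end{proof}

\section{On $M$-invariant Radon measures}\label{sec_invariant}
In this section $\nu$ is any $M$-invariant Radon measure on $\Gamma\backslash G$. We identify left $\Gamma$-invariant subsets of $G$ with subsets of $\Gamma\backslash G$.
Fix a nilpotent element $Z\in\fl$ with non-zero component in every simple ideal, and let $u(\tau)=\exp(\tau Z)$. Then $\Ad(M^0)Z$ spans $\fl$.
We quote two results on unipotent flows. The first is Ratner's equidistribution theorem~\cite{Ra}, combined with Shah's description~\cite{Sh} of orbit closures in arithmetic quotients.

\begin{thm}\label{thm_ratner}
If $\Ad(g)Z$ lies in no proper rational subalgebra of $\fg$, then the trajectory $\Gamma gu(\tau)$, $\tau\geq0$, is equidistributed for the Haar probability measure on $\Gamma\backslash G$.
\end{thm}

The second is due to Dani and Margulis~\cite{DM}. Covolumes are taken in the linear span, with respect to a fixed Euclidean norm on $\fg$.

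\begin{thm}\label{thm_DM}
For each $\theta>0$ there is a compact set $\Omega\subset\Gamma\backslash G$ such that every $g\in G$ satisfies one of the following conditions.
\begin{enumerate}
\item[(a)] For all large $T$, the set of $\tau\in[0,T]$ with $\Gamma gu(\tau)\in\Omega$ has measure at least $T/2$.
\item[(b)] The element $\Ad(g)Z$ lies in a proper rational parabolic subalgebra, whose nilradical $\mathfrak u$ is such that $\Ad(g)^{-1}(\mathfrak u\cap\fg(\ZZ))$ has covolume less than $\theta$.
\end{enumerate}
\end{thm}

\begin{defn}
Let $\Sigma^\pm$ be the set of $g\in G$ for which $\Ad(g)\fn^\pm$ is rational, and let $\Sigma^0$ be the set of $g$ for which $\Ad(g)\fa$ is rational.
For $g\in\Sigma^\pm$ let $v^\pm(g)$ be the covolume of $\fn^\pm\cap\Ad(g)^{-1}\fg(\ZZ)$. Outside $\Sigma^\pm$ put $v^\pm=\infty$.
\end{defn}
The set $\Sigma^0$ is a countable union of cosets $gM$. The functions $v^\pm$ are left invariant under $\Gamma$ and right invariant under $u(\tau)$, and
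\begin{equation}\label{eq_scaling}
 v^\pm(g\exp(\tau\xi_0))\:=\:e^{\mp\tau\dim N}v^\pm(g)\:.
\end{equation}

\begin{lem}\label{lem_generic}
For $\nu$-almost every $g$, each rational subspace of $\fg$ containing $\Ad(g)Z$ contains $\Ad(g)\fl$.
\end{lem}
\begin{proof}[Proof of Lemma~\ref{lem_generic}]
Fix a rational subspace $\fh$ and $g\in G$. The condition $\Ad(gm)Z\in\fh$ is analytic in $m\in M^0$. So it holds either on a Haar null set or everywhere, and in the second case $\Ad(g)\fl\subset\fh$.
Now use Fubini's theorem and the countability of the set of $\fh$.
\end{proof}

\begin{prop}\label{prop_finiteness}
The sets $\Sigma^+\setminus\Sigma^-$ and $\Sigma^-\setminus\Sigma^+$ are null sets, and the complement of $\Sigma^+$ in $\Gamma\backslash G$ has finite measure. For $H\geq2$,
\begin{equation*}
 \nu\bigl(\{g\in\Gamma\backslash G\mid H^{-1}\leq v^+(g)\leq H\}\bigr)\:\ll\:\log H\:.
\end{equation*}
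\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_finiteness}]
The only proper parabolic subalgebras $\fq$ containing $\fl$ are $\fp^\pm$. Indeed, $\fl$ lies in a Levi factor of $\fq$, whose center centralizes $\fl$ and hence equals $\fa$.
Let $Y_\theta\subset\Gamma\backslash G$ be the $u(\tau)$-invariant set on which $v^+\geq\theta$ and $v^-\geq\theta$.
By Lemma~\ref{lem_generic}, almost no point of $Y_\theta$ satisfies condition (b) of Theorem~\ref{thm_DM}. So Fatou's lemma gives
\begin{equation*}
 \tfrac12\nu(Y_\theta)\:\leq\:\liminf_{T\to\infty}\int_{Y_\theta}\frac1T\int_0^T\mathbf 1_\Omega(gu(\tau))\,d\tau\,d\nu(g)\:\leq\:\nu(\Omega)\:<\:\infty\:.
\end{equation*}

Cut $\Sigma^+\setminus\Sigma^-$ into the strips $e^k\leq v^+<e^{k+1}$, $k\in\ZZ$. By (\ref{eq_scaling}) they all have the same measure. Those with $k\geq0$ are disjoint subsets of $Y_1$, so this measure is zero. The set $\Sigma^-\setminus\Sigma^+$ is treated in the same way.
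The complement of $\Sigma^+\cup\Sigma^-$ lies in $Y_1$.

On $\Sigma^+\cap\Sigma^-$ the Killing form pairs the two lattices integrally and non-degenerately. So $v^+v^-$ is bounded below there by a positive constant.
Hence the strip $1\leq v^+<e$ lies in some $Y_\theta$. The last claim now follows from (\ref{eq_scaling}).
\end{proof}

\begin{prop}\label{prop_classification}
If $\nu(\Sigma^0)=0$, then $\nu$ is a multiple of the Haar measure.
\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_classification}]
As $\fa$ is the center of the orthogonal complement of $\fn^+\oplus\fn^-$, we have $\Sigma^+\cap\Sigma^-\subset\Sigma^0$. So by Proposition~\ref{prop_finiteness}, $\Sigma^\pm$ are null sets and $\nu$ is finite.

Let $\fh(g)$ be the smallest subalgebra containing $\fl$ for which $\Ad(g)\fh(g)$ is rational.
This is a Borel map from $\Gamma\backslash G$ to the Grassmannians of $\fg$, and $\fh(ga)=\Ad(a)^{-1}\fh(g)$ for $a\in A$.
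So the image of $\nu$ is a finite $A$-invariant measure.
As $\ad\xi_0$ is diagonalizable over $\RR$, every $A$-orbit in a Grassmannian converges to a fixed point. By Poincar\'e recurrence, $\fh(g)$ is therefore $A$-stable for almost all $g$.
Then it is the sum of $\fl$ and some of the spaces $\fa$, $\fn^+$, $\fn^-$.

If $\fh(g)$ contains neither $\fn^+$ nor $\fn^-$, its centralizer is $\fa$, and $g\in\Sigma^0$.
If it contains exactly one of them, this one is the radical of the restriction of the Killing form of $\fg$ to $\fh(g)$, and $g\in\Sigma^+\cup\Sigma^-$.
So for almost all $g$ it contains both, that is $\fh(g)=\fg$.
By Lemma~\ref{lem_generic}, almost every $g$ thus satisfies the hypothesis of Theorem~\ref{thm_ratner}.
For $\psi\in C_c(\Gamma\backslash G)$ we get by dominated convergence
\begin{equation*}
 \int\psi\,d\nu\:=\:\lim_{T\to\infty}\int\frac1T\int_0^T\psi(gu(\tau))\,d\tau\,d\nu(g)\:=\:\frac{\nu(\Gamma\backslash G)}{\vol(\Gamma\backslash G)}\int_{\Gamma\backslash G}\psi\,dg\:.\qedhere
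\end{equation*}
\end{proof}

\section{Poincar\'e series on rational orbits}\label{sec_poincare}
We return to a limit measure $\nu$ of section~\ref{sec_limit}.
The following is an amplification argument in the manner of \cite{RS,BL,SV2}. The divergent orbits in $\Sigma^+\cap\Sigma^-$ have infinite volume, but by Proposition~\ref{prop_finiteness} they cost only a logarithm.

\begin{prop}\label{prop_no_orbits}
Every limit measure satisfies $\nu(\Sigma^0)=0$.
\end{prop}
\begin{proof}[Proof of Proposition~\ref{prop_no_orbits}]
We have to show $\beta(g_0)=0$ for $g_0\in\Sigma^0$.
Let $\ell$ also denote the sum of the Haar measures on the countably many cosets in $\Sigma^0$. This measure is left invariant under $\G(\QQ)$, and $\beta^2\ell$ is the restriction of $\nu$ to $\Sigma^0$.
Fix a compact set $C\subset g_0M$ with $\ell(C)>0$, and define the Poincar\'e series
\begin{equation*}
 \Theta_p(g)\:=\:\sum_{\delta\in\Delta_\mu}\mathbf 1_C(\delta^{-1}g)\:.
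\end{equation*}
It is a function on $\Gamma\backslash\Sigma^0$ which vanishes outside $\Gamma\backslash\Delta_\mu C$. Constants may depend on $\nu$, $g_0$ and $C$.

{\it The product with $\beta$.}
By unfolding and Lemma~\ref{lem_recurrence}, we have for large $p$
\begin{equation}\label{eq_product}
 \int_{\Gamma\backslash\Sigma^0}\beta\,\Theta_p\,d\ell\:=\:\ell(C)\sum_{\delta\in\Gamma\backslash\Delta_\mu}\beta(\delta g_0)\:\gg\:p^{\lVert\mu\rVert_G+\eta}\beta(g_0)\:.
\end{equation}

{\it The mass of the support.}
If $g_0\notin\Sigma^+$, then $\Delta_\mu C$ does not meet $\Sigma^+$.
If $g_0\in\Sigma^+$, then $\lvert\log v^+\rvert\ll\log p$ on $\Delta_\mu C$, because $\Ad(\delta)^{\pm1}\fg(\ZZ)\subset p^{-O(1)}\fg(\ZZ)$ for $\delta\in\Delta_\mu$.
In both cases Proposition~\ref{prop_finiteness} yields
\begin{equation}\label{eq_support}
 \int_{\Gamma\backslash\Delta_\mu C}\beta^2\,d\ell\:\ll\:\log p\:.
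\end{equation}

{\it The norm of $\Theta_p$.}
Unfolding once more, we get
\begin{equation*}
 \int_{\Gamma\backslash\Sigma^0}\Theta_p^2\,d\ell\:=\:\sum_{\delta\in\Gamma\backslash\Delta_\mu}\sum_{\delta'\in\Delta_\mu}\ell(C\cap\delta^{-1}\delta'C)\:=\:\sum_{h\in\G(\ZZ[1/p])}c(h)\,\ell(C\cap hC)\:,
\end{equation*}
with $c(h)$ as in Definition~\ref{def_mu}.
Only elements $h$ of the compact set $C'=CC^{-1}\subset g_0Mg_0^{-1}$ contribute. They belong to $\mathbf H(\QQ)$, where $\mathbf H$ is the centralizer of the rational line $\Ad(g_0)\fa$.
If two of them, $h$ and $h'$, satisfy $hK_p=h'K_p$, then $h^{-1}h'$ lies in the finite set $\Gamma\cap C'^{-1}C'$. So the integral is
\begin{equation*}
 \ll\sum_{h\in\mathbf H(\QQ_p)/(\mathbf H(\QQ_p)\cap K_p)}c(h)\:.
\end{equation*}
The rational lines $\fa$ and $\Ad(g_0)\fa$ are conjugate over $\CC$. So they are conjugate by some $k\in\G(F)$, where $F$ is a number field.
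For all but finitely many primes $p$ which split completely in $F$, an embedding $F\to\QQ_p$ takes $k$ into $K_p$, and $\mathbf H(\QQ_p)=k\mathbf M(\QQ_p)k^{-1}$.
For these infinitely many primes, Lemma~\ref{lem_returns} shows
\begin{equation}\label{eq_norm}
 \int_{\Gamma\backslash\Sigma^0}\Theta_p^2\,d\ell\:\ll\:p^{2\lVert\mu\rVert_G+2\eta-\frac12}\:.
\end{equation}

By the Cauchy--Schwarz inequality, (\ref{eq_product}), (\ref{eq_support}) and (\ref{eq_norm}) imply $\beta(g_0)^2\ll p^{-1/2}\log p$. Letting $p\to\infty$, we obtain $\beta(g_0)=0$.
\end{proof}

\section{Equidistribution}\label{sec_equi}
We normalize the Haar measure $dg$ on $G$ so that it projects to $dx$ on $X$. Fix a non-negative function $\phi_0\neq0$ in $C_c(X)$, and put
\begin{equation*}
 m(t)\:=\:\int_X\phi_0\lvert E_t\rvert^2\,dx\Big/\int_X\phi_0\,dx\:>\:0\:.
\end{equation*}

\begin{thm}\label{thm_main}
For all $\phi\in C_c(X)$ and all $\psi\in C_c^\infty(T^\ast X)$,
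\begin{align*}
 \lim_{t\to\infty}\frac1{m(t)}\int_X\phi\,\lvert E_t\rvert^2\,dx&\:=\:\int_X\phi\,dx\:,\\
 \lim_{t\to\infty}\frac1{m(t)}\bigl\langle\mathrm{Op}_{1/t}(\psi)E_t,E_t\bigr\rangle&\:=\:\int_G\psi([g,\xi_0])\,dg\:.
\end{align*}
\end{thm}
\begin{proof}[Proof of Theorem~\ref{thm_main}]
Every sequence $t_j\to\infty$ has a subsequence with a limit measure $\nu\neq0$.
By Propositions~\ref{prop_invariance}, \ref{prop_no_orbits} and \ref{prop_classification}, $\nu=c\,dg$ for some constant $c>0$.
So along this subsequence $\lvert u_j\rvert^2dx$ tends to $c\,dx$, and in particular
\begin{equation*}
 m(t_j)\,\lVert E_{t_j}\rVert^{-2}_{L^2(\Omega_0)}\:\longrightarrow\:c\:.
\end{equation*}
Hence both formulae hold along the subsequence. Their right hand sides do not depend on it, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_general} and \ref{thm_siegel}]
By Theorem~\ref{thm_main}, the measures $m(t)^{-1}\lvert E_t\rvert^2dx$ converge vaguely to $dx$ on $\Gamma\backslash X$. So they converge on every compact set whose boundary has volume zero. This is Theorem~\ref{thm_general}.

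For $\G=\Sp_n$ and the Siegel parabolic we have $a(g)^{\rho_P}=\det(\im Z)^{(n+1)/4}$, where $Z=g\cdot i$.
So $E(g,s)=E^{(n)}\bigl(Z,\frac{n+1}{4}(1+s)\bigr)$, and Theorem~\ref{thm_siegel} is a special case of Theorem~\ref{thm_general}.
\end{proof}

\end{document}
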